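\documentclass[10pt,letterpaper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{limittheorem}{Theorem~\ref{limit}}
\newtheorem*{exttheorem}{Theorem~\ref{ext}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Surface groups of atoroidal fully irreducible automorphisms
via sphere exchanges in $\sharp_r(S^2\times S^1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed surface subgroups of $\Out(F_r)$ whose orbit maps to the
free factor complex are quasi-isometric embeddings and whose nontrivial
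elements are all atoroidal and fully irreducible. The automorphisms are obtained
by exchanging spheres in $\sharp_r(S^2\times S^1)$ according to a tiling of the
hyperbolic plane by triangles and squares. These subgroups also embed
quasi-isometrically in the co-surface graph, and the corresponding extensions of
$F_r$ are hyperbolic.
\end{abstract}

\maketitle

\section{Introduction}

An outer automorphism of the free group $F_r$ is \emph{fully irreducible} if no
positive power fixes the conjugacy class of a proper free factor. It is
\emph{atoroidal} if no positive power fixes a nontrivial conjugacy class.
Automorphisms with both properties are the closest relatives of pseudo-Anosov
maps of closed surfaces, and one would like to know which groups can be made
entirely of them.

The standard source of such groups is ping pong. It has been played with powers
of fully irreducibles \cite{BFH,KL}, and with Dehn twists by Clay and Pettet
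\cite{CP} and by G\"ultepe \cite{Gul}. G\"ultepe works in
$\sharp_r(S^2\times S^1)$ and shows that two twists which are far apart in the
intersection graph generate a free group whose elements are atoroidal fully
irreducibles, apart from conjugates of powers of the twists. Dowdall and Taylor
\cite{DT1,DT2} and Hamenst\"adt and Hensel \cite{HH} developed the theory of
\emph{convex cocompact} subgroups, those which embed quasi-isometrically in the
free factor complex $FF_r$. Further constructions of purely atoroidal groups are
in \cite{Uya,GG}.

All of these constructions produce virtually free groups. For mapping class
groups, the question of whether a convex cocompact subgroup can be a closed
surface group goes back to Farb and Mosher \cite{FM}; see \cite{DDLRS} for a
recent account. The surface groups of Leininger and Reid \cite{LR} contain
reducible elements. Those of Kent and Leininger \cite{KeL} are purely
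pseudo-Anosov, but a mapping class of a punctured surface is never atoroidal. We
answer the question for $\Out(F_r)$, in its atoroidal form.

\begin{theorem}\label{main}
Let $r=2N-1$, where $N$ is a sufficiently large prime. Then $\Out(F_r)$ contains
a subgroup $\Gamma$, isomorphic to the fundamental group of a closed orientable
surface of genus at least two, such that
\begin{enumerate}
\item the orbit maps $\Gamma\to FF_r$ are quasi-isometric embeddings;
\item every nontrivial element of $\Gamma$ is atoroidal and fully irreducible.
\end{enumerate}
\end{theorem}

We now describe the steps of the proof.

\medskip\noindent{\bf Exchanging spheres:}
Our marked graphs are cyclic covers of the $1$--skeleton of a tetrahedron, with
two edges deleted. Each face of the tetrahedron is covered by an arc. The basic
move collapses such an arc and expands a different one. In the dual sphere system
in $\sharp_r(S^2\times S^1)$, this exchanges the spheres inside one punctured
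$3$--sphere. The moves satisfy relations of lengths three and four, which fit
together into a closed surface. We record the state of the graph by finitely many
bits, a device reminiscent of the game of Jankiewicz, Norin and Wise \cite{JNW}.

\medskip\noindent{\bf Markers and lower bounds:}
Two points which are close on the old arc are far apart on the new one. This
takes the place of the twisting inequalities used in \cite{HT,CP,Gul}. We join any
two points of the tiling by a \emph{good route}. Along such a route every line of
$F_r$ contains a segment, called a \emph{marker}, which multiplies in the forward
or in the backward direction.

\medskip\noindent{\bf Whitehead graphs and limit trees:}
The descendants of a marker eventually cover almost all of each arc. From this we
show that certain Whitehead graphs are connected. Following an idea of Bestvina,
Feighn and Handel \cite{BFH}, we deduce that no proper free factor carries a line
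without forward markers. This gives the following result, in which the graphs at
the ends of a route are as defined in Section~\ref{markers}.

\begin{theorem}\label{limit}
Consider a sequence of finite good routes through a fixed square, whose two halves
have lengths tending to infinity. Suppose the marked graphs at their two ends
converge projectively to trees $T^-$ and $T^+$. Then $T^-$ and $T^+$ are free and
arational, and their dual laminations are disjoint.
\end{theorem}

The description of $\partial FF_r$ in \cite{BR,Ham} then yields
Theorem~\ref{main}. Finally we pass to the co-surface graph of \cite{DT2}, a
version of the intersection graph.

\begin{theorem}\label{ext}
The group $\Gamma$ embeds quasi-isometrically in the co-surface graph. Its
preimage in $\operatorname{Aut}(F_r)$ is a hyperbolic group, which is an extension
of $F_r$ by a closed surface group.
\end{theorem}

\section{Preliminaries}

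\subsection{Lines}
Write $F=F_r$, with $r\ge3$. A \emph{line} is a pair of distinct points of
$\partial F$. For a marked graph $Y$, we realize each line as a geodesic in the
universal cover $\wt Y$. The lines containing a given finite path form a compact
open set. Edges have length one, and $|g|_Y$ is the translation length of $g\in F$.

A finitely generated subgroup $P$ \emph{carries} a line if some translate of the
line lies in the minimal subtree $T_P\subset\wt Y$. We call $P$
\emph{cyclonormal} if $P\cap gPg^{-1}$ is cyclic or trivial for all $g\notin P$.
Free factors are cyclonormal.

\begin{lemma}\label{cyclo}
Let $P$ be finitely generated and cyclonormal. Suppose a line $\ell$ has
arbitrarily long segments contained in intersections $T_P\cap gT_P$ with
$g\notin P$. Then the axis of some nontrivial element is a limit of translates of
$\ell$.
\end{lemma}

\begin{proof}
Each segment gives an immersed path in a nondiagonal component of the fiber
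product of $T_P/P$ with itself over $Y$ \cite{Sta}. There are finitely many
components, and each is a finite graph of rank at most one. A long immersed path
in such a graph winds many times around its circle.
\end{proof}

\subsection{Trees and the free factor complex}
The complex $FF_r$ is hyperbolic \cite{BF}. Let $\pi\colon CV_r\to FF_r$ be the
coarse projection from outer space. The closure of $CV_r$ is compact and consists
of very small trees, whose arc stabilizers are cyclic or trivial \cite{CL}. A very
small tree has finitely many orbits of branch points, and their stabilizers are
finitely generated \cite{GL}. These stabilizers are proper and cyclonormal, and
every elliptic element lies in one of them.

The \emph{dual lamination} of a tree $T$ is
\[
L(T)=\bigcap_{\eta>0}\ov{\{\text{axes of elements }g\ne1\text{ with }|g|_T<\eta\}}.
\]
It is nonempty if $T\in\partial CV_r$ \cite{CHL}. Such a tree is
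\emph{arational} if every proper free factor acts on it freely and discretely
\cite{Rey}. We use the following two theorems.

\begin{theorem}[\cite{BR,Ham}]\label{BR}
If points $Y_\nu\in CV_r$ converge to an arational tree $T$, then $\pi(Y_\nu)$
converges to a point of $\partial FF_r$ determined by $T$. Two arational trees
determine the same point if and only if they have the same dual lamination.
\end{theorem}

\begin{theorem}[\cite{DT1,DT2}]\label{DT}
Suppose a finitely generated subgroup of $\Out(F_r)$ embeds quasi-isometrically in
$FF_r$ and all its elements of infinite order are atoroidal. Then it embeds
quasi-isometrically in the co-surface graph, and its preimage in
$\operatorname{Aut}(F_r)$ is hyperbolic.
\end{theorem}

\section{Sphere Exchanges: The Geometric Picture}

\subsection{The graphs}
The letters $i,j,k,l$ always denote the numbers $0,1,2,3$ in some order. All our
graphs have vertex set $V_0\sqcup\dots\sqcup V_3$, where $V_i=\{i\}\times\ZZ/N$.

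Each of the six unordered pairs $ij$ is a \emph{class}, and each class has two
\emph{sheets}. A sheet of class $ij$, with $i<j$, has a \emph{voltage}
$v\in\ZZ/N$. It consists of an edge from $(i,x)$ to $(j,x+v)$ for each $x$. The
four sheets of the classes $01$ and $23$ also have a \emph{cut} $c\in\ZZ/N$, and
the edge starting at $(i,c)$ is deleted. We call it the \emph{missing edge} of the
sheet. The voltages and cuts make up $16$ parameters.

A \emph{state} $s$ is a choice of one sheet in each class, and $Y_s$ is the union
of the chosen sheets. The \emph{face} $\Phi_i$ of $Y_s$ is the subgraph spanned by
the vertices outside $V_i$. Its \emph{legs} are the edges with an endpoint in
$V_i$. There are $32$ possible faces. For a face $\Phi$, let $t(\Phi)$ be the
signed sum of its three voltages around the triangle $jkl$. It is defined up to
sign.

Fix
\[
R=20,\qquad \epsilon=10^{-4},\qquad m=4\cdot10^4,\qquad K=10^6.
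\]
We will meet linear relations among the parameters whose coefficients are bounded
by an absolute constant. Let $B$ be an absolute constant exceeding all these
bounds. Write $\|x\|$ for the distance from $x$ to $0$ in $\ZZ/N$. We choose the
parameters so that:
\begin{enumerate}
\item[(G1)] they satisfy no nontrivial linear relation with integer coefficients of
absolute value at most $B$;
\item[(G2)] $\epsilon N\le\|t(\Phi)/t(\Phi')\|\le(\frac12-\epsilon)N$ for any two
distinct faces $\Phi,\Phi'$.
\end{enumerate}
For random parameters, (G1) fails with probability $O(1/N)$. The linear forms
$t(\Phi)$ and $t(\Phi')$ are independent, so (G2) fails with probability at most
$32^2\cdot4\epsilon+O(1/N)$. Thus the choice is possible for every large prime $N$.

Every face has exactly one missing edge, and $t(\Phi)\neq0$. Hence every face is an
arc with $3N$ vertices, which becomes a circle when its missing edge is restored.
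The graph $Y_s$ is connected and has rank $2N-1$.

\subsection{The surface}
The \emph{exchange} $(i;j)$ switches the sheets in the two classes $jk$ and $jl$.
It replaces $\Phi_i$ by another tree on the same vertices. So it induces an
isomorphism of fundamental groupoids, which fixes the vertices and the legs of
$\Phi_i$, and sends each edge of the old tree to the path in the new tree with the
same endpoints. This isomorphism fixes every edge of $\Phi_j$. There are three
relations.
\begin{itemize}
\item Performing $(i;j)$ twice gives the identity.
\item Performing $(i;j)$, $(i;k)$ and $(i;l)$ in any order gives the identity.
Indeed, each class of $\Phi_i$ is switched twice, and paths in a tree are
determined by their endpoints.
\item The exchanges $(i;j)$ and $(j;i)$ commute. The first rewrites the edges of
classes $jk,jl$ using only the classes $jk,jl,kl$. The second rewrites those of
classes $ik,il$ using only $ik,il,kl$. Each fixes all remaining edges.
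\end{itemize}

We build a finite $2$--complex whose vertices, called \emph{sites}, are the pairs
$(s,l)$. If $(i;j)$ takes $s$ to $s'$, join $(s,l)$ to $(s',k)$ by an edge labelled
$(i;j)$. Attach a \emph{triangle of type $i$} along each circuit
$(i;j),(i;l),(i;k)$. Attach a \emph{square of type $\{i,j\}$} along each circuit
$(i;j),(j;i),(i;j),(j;i)$. The six edges at $(s,l)$ then occur in the cyclic order
\[
(i;k),\ (i;j),\ (j;i),\ (j;k),\ (k;j),\ (k;i),
\]
with triangles and squares alternating between them. So each component is a closed
surface, whose Euler characteristic is $-\frac14$ times its number of sites. Let
$\Sigma$ be a component, replaced by a double cover if it is not orientable.

From now on we work in the tiled plane $\wt\Sigma$. By the three relations, the
exchanges identify the groupoids at all its sites. Thus each site $u$ has a graph
$Y_u$ marked by a single free group $F$ of rank $r=2N-1$, and the trees $\wt Y_u$
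have a common vertex set. The monodromy is a homomorphism
$\rho\colon\pi_1\Sigma\to\Out(F)$, for which $u\mapsto Y_u$ is equivariant.

\subsection{Rails and routes}
The two edges of the form $(\,\cdot\,;j)$ at a site are opposite each other.
Following such edges gives a \emph{rail of type $j$}. The face $\Phi_j$ is the same
at all sites of a rail $L$ of type $j$, and we denote it by $\Phi_L$.

Each edge of a rail has a square on its \emph{inner} side and a triangle on its
\emph{outer} side. Two consecutive inner squares are adjacent to a common triangle,
and two consecutive outer triangles are adjacent to a common square.

Three rails pass through each corner of a square $\sigma$. Two contain sides of
$\sigma$, and we call the third the \emph{corner rail}. If a triangle is adjacent to
$\sigma$, then its other two sides lie on corner rails of $\sigma$.

A \emph{route} is a sequence $\dots,\sigma_{n-1},c_n,\sigma_n,\dots$ in which each
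triangle $c_n$ is adjacent to the squares $\sigma_{n-1}$ and $\sigma_n$. It is
\emph{straight} at $\sigma_n$ if $c_n$ and $c_{n+1}$ lie on opposite sides of
$\sigma_n$, and it \emph{turns} there otherwise. The inner squares of a rail form a
route which is straight everywhere.

\begin{definition}
A route is \emph{good} if
\begin{enumerate}
\item[(a)] $\sigma_{n-1}\ne\sigma_n$ and $c_n\neq c_{n+1}$ for all $n$;
\item[(b)] it does not turn at four consecutive squares;
\item[(c)] there are no $p,q$ with $q-p\ge2$ such that $c_{p+1},\dots,c_q$ are
consecutive outer triangles of a rail and $\sigma_p,\sigma_q$ are inner squares of
that rail.
\end{enumerate}
\end{definition}

Subroutes and reverses of good routes are good.

\begin{lemma}\label{routes}
Any two squares are joined by a good route.
\end{lemma}

\begin{proof}
Choose a route which minimizes the number of triangles plus $\frac23$ times the
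number of turns. Deleting a repetition lowers this cost, so (a) holds. If (c) fails,
go from $\sigma_p$ to $\sigma_q$ through the inner squares instead. This saves one
triangle, removes at least one turn and creates at most two, so it lowers the cost.

Suppose the route turns at both $\sigma_{n-1}$ and $\sigma_n$. Let $x$ and $y$ be the
corners of $c_n$ at which it meets $c_{n-1}$ and $c_{n+1}$. Let $z$ be the corner of
$c_n$ common to $\sigma_{n-1}$ and $\sigma_n$. If $x=y=z$, then $c_{n-1}$ and
$c_{n+1}$ are adjacent to a common square, and the route can be shortened. If
$x\ne z=y$, replace $c_n,\sigma_n$ by the third triangle at $z$ and the square it
shares with $c_{n+1}$. This makes the route straight at $\sigma_{n-1}$ and lowers the
cost. The case $x=z\ne y$ is symmetric. Hence $xy$ is the third side of $c_n$, and
$c_{n-1},c_n,c_{n+1}$ are consecutive outer triangles of the rail through $xy$.

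Four consecutive turns therefore give five consecutive outer triangles of one rail.
Keep the first and the last, and join them through the five inner squares. This adds
one triangle and removes two turns, again lowering the cost. So (b) holds.
\end{proof}

\section{Lower Bounds along Good Routes}

\subsection{The graph of a square}
Let $\sigma$ be a square of type $\{i,j\}$. A \emph{block} is a component of
$\Phi_i\cap\Phi_j$. It is an edge of class $kl$, or an endpoint of a missing edge of
that class. At any corner $u$ of $\sigma$, the graph $Y_u$ is the union of the trees
$\Phi_i$ and $\Phi_j$ with the edges of class $ij$. So it is homotopy equivalent to
the graph $Y_\sigma$ which has two vertices $D_i,D_j$, joined by one edge for each
block and one for each edge of class $ij$. The exchanges around $\sigma$ preserve the
blocks, the edges of class $ij$, and the vertex sets of the lifts of $\Phi_i$ and
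$\Phi_j$. Hence the marked graph $Y_\sigma$ does not depend on $u$.

The \emph{ports} of $D_i$ are the blocks and the vertices of $V_j$ incident to an edge
of class $ij$. They correspond to the edges of $Y_\sigma$. A line in $\wt Y_\sigma$
passes through a lift of $D_i$ from a port $p$ to a port $q\ne p$ if and only if, in
$\wt Y_u$, it enters the corresponding lift of $\Phi_i$ at a vertex of $p$ and leaves
it at a vertex of $q$. This holds for every corner $u$.

The face $\Phi_i$ takes two values on the corners of $\sigma$, one on each of two
opposite sides.

\begin{lemma}\label{heavy}
For distinct ports $p,q$ of $D_i$, the distances from $p$ to $q$ in these two trees
have sum at least $K$.
\end{lemma}

\begin{proof}
Otherwise the two paths, together with at most two edges of class $kl$, form a closed
walk of length at most $K+2$. Its total voltage is zero. The first path runs
monotonically around the triangle $jkl$, and its sheets of classes $jk$ and $jl$ do not
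occur in the rest of the walk. By (G1) it has no edge of these classes. So it lies in
a single block, which contradicts $p\ne q$.
\end{proof}

Let $M$ be the corner rail of $\sigma$ at $u$, and let $L$ be the rail through a side
of $\sigma$ not containing $u$. We say that $M$ \emph{feeds} $L$. The faces $\Phi_M$
and $\Phi_L$ have exactly one class in common. A \emph{triple} is a path of length
three in $\Phi_M$ whose middle edge has this class.

\begin{lemma}\label{feed}
\begin{enumerate}
\item Let $u,u'$ be consecutive sites of a rail $L$. If a line contains a path in a
lift of $\Phi_L$ in $\wt Y_u$, then in $\wt Y_{u'}$ it contains the same path, except
possibly for its first and last edges.
\item Suppose $M$ feeds $L$ as above. Each lift of a triple to $\wt Y_u$ determines a
path of length at least $K-1$ in a lift of $\Phi_L$, at either corner of $\sigma$ on
$L$. Every line containing the triple contains this path. Edge-disjoint triples on a
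line give edge-disjoint paths, in the same order.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let the edge $uu'$ be labelled $(i;j)$. The exchange preserves the sequence of legs
of $\Phi_i$ crossed by the line. Two legs which were joined by an edge of class $kl$
are still joined by it.

(2) Name the types so that $L$ has type $j$ and $M$ has type $l$. A triple has classes
$ji,ik,kj$, with middle edge $xy$, where $x\in V_i$ and $y\in V_k$. A line containing
it passes through a lift of $D_j$ between the port $x$ and the block of $y$. These
ports are at distance one in the face $\Phi_j$ at $u$. By Lemma~\ref{heavy} they are at
distance at least $K-1$ in $\Phi_L$, and we take the path joining them. Edge-disjoint
triples give distinct vertices of the line in $\wt Y_\sigma$, in the same order.
\end{proof}

\subsection{Markers}\label{markers}
Fix a good route which is straight at $\sigma_p$. For $n>p$ we define a rail $M_n$,
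containing a side of $c_n$ which is not on $\sigma_n$. It is then the corner rail of
$\sigma_n$ at a corner $u_n$ of $c_n$. Let $M_{p+1}$ contain the side of $c_{p+1}$ on
$\sigma_p$. Given $M_n$, consider the side of $c_{n+1}$ on $\sigma_n$.
\begin{enumerate}
\item[(I)] If this side does not contain $u_n$, let $M_{n+1}$ be the rail containing
it. Then $M_n$ feeds $M_{n+1}$.
\item[(II)] Otherwise $c_{n+1}$ is the next outer triangle of $M_n$, and we put
$M_{n+1}=M_n$. By (c), $\sigma_{n+1}$ is not an inner square of this rail. So $u_{n+1}$
is the next site along it.
\end{enumerate}
Case (I) occurs at every straight square, so (II) occurs at most three times in a row.

At a straight square $\sigma_n$, the rail $M_{n+1}$ and the site $u_{n+1}$ do not
depend on $p$. Put $Y_n^+=Y_{u_{n+1}}$. A \emph{forward marker} at $\sigma_n$ is a
path of length $R$ in a lift of $\Phi_{M_{n+1}}$ to $\wt Y_n^+$. Reversing the route
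defines $Y_n^-$ and \emph{backward markers}. Everything we prove about forward markers
applies equally to backward ones. The \emph{graphs at the ends} of a finite route are
$Y^-$ at its first straight square and $Y^+$ at its last.

If the straight square $\sigma_n$ has type $\{i,j\}$ and $c_n$ has type $i$, we call
$D_i$ the \emph{longitudinal} vertex of $Y_{\sigma_n}$ and $D_j$ the \emph{transverse}
vertex. Forward and backward markers lie in the two values of $\Phi_j$.

\begin{proposition}\label{grow}
Let $\sigma_p$ and $\sigma_n$ be straight squares of a good route, with $p<n$.
\begin{enumerate}
\item Every line contains a forward or a backward marker at $\sigma_n$. If it contains
no forward marker there, then each of its passages through a lift of the transverse
vertex gives a path of length at least $K-R$ in the corresponding lift of $\Phi_j$ to
$\wt Y_n^-$.
\item A forward marker $w$ at $\sigma_p$ has at least $2^{(n-p)/4}$ edge-disjoint
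forward markers at $\sigma_n$ as \emph{descendants}. They lie on every line containing
$w$, in a segment whose length is bounded in terms of $N$ and $n-p$. The assignment is
$F$--equivariant and preserves the order of edge-disjoint markers on a line.
\item If the axis of $g$ contains a forward marker at $\sigma_p$, then
$|g|_{Y_n^+}\ge2^{(n-p)/4}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Every line passes through lifts of both vertices of $Y_{\sigma_n}$, so (1) follows from
Lemma~\ref{heavy}.

For (2), after at most three steps of kind (II) a marker retains at least $R-6$ edges,
by Lemma~\ref{feed}(1). It therefore contains two edge-disjoint triples. At the next
step of kind (I), each of them gives a path in which we choose a new marker
equivariantly. There are at least $(n-p)/4$ steps of kind (I). The length bound holds
because an exchange multiplies distances by at most $3N$, and each new marker lies in
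a lift of a face which contains a vertex of its parent.

For (3), the markers $w$ and $g^Rw$ are edge-disjoint. So the descendants of $w$ lie
between the initial point $x$ of the first of them and $g^Rx$. Hence
$R|g|_{Y_n^+}\ge R\,2^{(n-p)/4}$.
\end{proof}

\subsection{Covering the faces}
A line $\ell$ \emph{covers} a rail $L$ at a site $u$ if every path of length $2R$ in
$\Phi_L$, at distance at least $m$ from both ends of this arc, lifts to a translate of
$\ell$ in $\wt Y_u$. The line \emph{lights} a corner $u$ of a square if it covers the
corner rail at a site at most four edges from $u$ along that rail. By
Lemma~\ref{feed}(1), every path of length three in that face, at distance more than
$m+10$ from the ends, then lifts to a translate of $\ell$ in $\wt Y_u$.

Let $\tau_n$ be the inner square of $M_n$ adjacent to $c_n$. It shares the corner $u_n$
with $\sigma_n$.

\begin{proposition}\label{cover}
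There is $T_0=T_0(N)$ with the following property. Suppose $\ell$ contains a forward
marker at a straight square $\sigma_p$ of a good route, and $\sigma_n$ is straight with
$n\ge p+T_0$. Then $\ell$ covers $M_{n+1}$ at $u_{n+1}$. It also lights the corner $u_n$
of $\sigma_n$, and a corner of $\tau_n$ other than $u_n$.
\end{proposition}

\begin{proof}
Suppose $M$ feeds $L$, and use the notation of the proof of Lemma~\ref{feed}(2). Index
the triples by their vertices $x\in V_i$. Call $x$ \emph{present} if its triple lifts to
a translate of $\ell$.

On the circle obtained from $\Phi_L$ by restoring its missing edge, $y$ is obtained from
$x$ by a rotation through an amount $\theta$ which is independent of $x$. Orient the
circle so that $\theta\le3N/2$, and number the vertices of the arc $\Phi_L$ from $0$ to
$3N-1$. If $x+\theta<3N$, the path determined by $x$ runs forward from $x$ to within one
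edge of $x+\theta$. In particular $\theta\ge K-1$. Otherwise the path runs backward and
has length at least $3N/2-1$.

\smallskip\noindent{\bf Step 1:} \emph{If at least $N/2-10$ consecutive triples of
$\Phi_M$ are present, then $\ell$ covers $L$ at both corners of the square on $L$.}

Let $w=[a,a+2R]$ be at distance at least $m$ from the ends of $\Phi_L$. If
$a+\theta<3N$, then the path of every $x\in[a-m,a]$ contains $w$. Otherwise
$a\ge\theta$, and the path of every $x$ with $x+\theta\in[a+2R+1,a+2R+m]$ contains $w$.
In both cases these $x$ include more than $1/\epsilon+2$ consecutive vertices of $V_i$
along $\Phi_L$. Their coordinates form a progression with difference $t(\Phi_L)$.

The present vertices contain a progression with difference $t(\Phi_M)$ and at least
$N/2-10$ terms. Divide by $t(\Phi_M)$. The second progression becomes an interval. By
(G2), the first goes all the way around $\ZZ/N$ in steps shorter than this interval. So
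they meet, and $w$ lifts to a translate of $\ell$.

\smallskip\noindent{\bf Step 2:} \emph{Eventually every $M_n$ is covered.}

Let $G$ be the number of paths of length $R$ in the face of the current rail which lift
to translates of $\ell$, counted at the site where that rail was introduced. Initially
$G\ge1$. At the next step of kind (I), at least $G/3$ vertices are present, by
Lemma~\ref{feed}(1). Suppose none of their paths runs backward. Then the new face has at
least $G+1$ such paths of length $R$: those starting at $x$, $x+1$ and $x+2$ for each
present $x$, and the one starting at $x+3$ for the last present $x$.

Since $G\le3N$, some path runs backward within $3N$ steps of kind (I). Its length is at
least $3N/2-1$, so Step 1 applies at the following step of kind (I). It then applies at
all later ones. From this point on $\ell$ covers $M_n$ within three edges of $u_n$, so it
lights the corner $u_n$ of $\sigma_n$.

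\smallskip\noindent{\bf Step 3:} \emph{The corner of $\tau_n$.}

We argue by induction. After a step of kind (I), we have $\tau_{n+1}=\sigma_n$, and its
corner $u_n\ne u_{n+1}$ is lit.

At a step of kind (II), let $d$ be the triangle at $u_n$ adjacent to both $\tau_n$ and
$\tau_{n+1}$. Let $u'$ and $u''$ be its other corners, on $\tau_n$ and $\tau_{n+1}$
respectively. If the lit corner of $\tau_n$ is not $u'$, its corner rail feeds the rail
through $u_nu'$. The latter is the corner rail of $\tau_{n+1}$ at $u_n$, so this corner is
lit by Step 1. If the lit corner is $u'$, then its corner rail contains $u'u''$ and is the
corner rail of $\tau_{n+1}$ at $u''$. This last case can occur only directly after a step
of kind (I). So the rail is covered within four edges of $u''$, and $u''$ is lit. Neither
$u_n$ nor $u''$ equals $u_{n+1}$.
\end{proof}

\section{Whitehead Graphs and Free Factors}

Let $\sigma_n$ be a straight square of a good route. For a line $\ell$, let
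$\Wh_n(\ell)$ be the graph whose vertices are the ports of the longitudinal vertex of
$Y_{\sigma_n}$. Two ports are joined when $\ell$ passes from one to the other at some lift
of that vertex.

\begin{proposition}\label{wh}
Suppose $\ell$ contains a forward marker at $\sigma_p$ and $\ell'$ contains a backward
marker at $\sigma_q$, where $p\le n-T_0$ and $q\ge n+T_0$. Then
$\Wh_n(\ell)\cup\Wh_n(\ell')$ is connected.
\end{proposition}

\begin{proof}
In this proof, \emph{bounded} means bounded by an absolute constant. Let $\sigma_n$ have
type $\{i,j\}$, let $c_n$ have type $i$, and let $M_n$ have type $l$. Write
$ij,ik,\dots$ for the sheets at $u_n$, and $\ov{ij},\ov{ik},\dots$ for the other sheets.

By Proposition~\ref{cover}, $\ell$ lights the corner $u_n$ of $\sigma_n$, the line $\ell'$
lights a corner of $\sigma_n$ on $c_{n+1}$, and $\ell$ lights a corner of $\tau_n$ other
than $u_n$. Reading off the exchanges around the two squares, the faces of these three
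corner rails are
\begin{align*}
\Phi&=\{ij,\,ik,\,jk\},\\
\Phi'&=\{ij,\,\ov{il},\,jl\}\quad\text{or}\quad\{ij,\,\ov{ik},\,\ov{jk}\},\\
\Psi&=\{il,\,ij,\,\ov{jl}\},\quad\{il,\,\ov{ij},\,jl\}\quad\text{or}\quad
\{il,\,\ov{ik},\,\ov{kl}\}.
\end{align*}
We call the two possibilities for $\Phi'$ \emph{adjacent} and \emph{diagonal}. In each
list, only the last sheet joins vertices of $\Phi_i$. Call an edge of the last sheet
\emph{defective} for the face if it is within $m+20$ of the missing edge on the restored
circle. This includes the missing edge itself, if it belongs to the last sheet.

Color each vertex of $\Phi_i$ by the component of $\Wh_n(\ell)\cup\Wh_n(\ell')$ containing
its port. A vertex has no port only if the sheet $ij$ has a cut, and it is then the
endpoint $z_0\in V_j$ of the missing edge. A nondefective edge of the last sheet of $\Phi$
or $\Phi'$ is the middle of a path of length three on a translate of $\ell$ or $\ell'$. So
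its endpoints have the same color.

Let $xy$ be a nondefective edge of the last sheet of $\Psi$, with $x\in V_l$. Then $\ell$
passes through $D_i$ in $Y_{\tau_n}$ between $x$ and the block containing $y$. The blocks of
$\tau_n$ come from the sheet $jk$. Let $y^*$ be the neighbor of $y$ in that sheet, if there
is one. Looking at the common corner $u_n$, we conclude that
\begin{equation}\label{third}
x\text{ has the color of }y\text{ or of }y^*.
\end{equation}

\smallskip\noindent{\bf The breaks are far apart.}
Let $Z$ be the circle formed by the sheets $jk,jl,kl$ in the adjacent case, and by
$jk,\ov{jk}$ in the diagonal case, with missing edges restored. Let $\beta$ be the signed
sum of its voltages. An edge of $Z$ is a \emph{break} if it is defective for $\Phi$ or
$\Phi'$, or is the missing edge of $kl$. If $z_0$ exists, its two edges in $Z$ are breaks,
and we count them as one. The color changes only at breaks, and their number is bounded.

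By (G1), distinct breaks are farther apart on $Z$ than any bound used below. To see this,
note that nearby vertices of $Z$ have coordinates differing by a bounded combination of the
voltages of $Z$. The coordinate of an endpoint of a break is a cut plus a bounded
combination of voltages. So breaks associated to different cuts are far apart. Two
defective edges of $\Phi$ differ by $\nu t(\Phi)$ with $\nu\ne0$ bounded, and $t(\Phi)$
involves the sheet $ik$, which is not in $Z$. The same reasoning applies to $\Phi'$.
Finally, $\Phi$ and $\Phi'$ share only the sheet $ij$. If it has a cut, the endpoints in
$V_j$ of their defective edges have coordinates $z_0+\nu t(\Phi)$ and $z_0+\nu't(\Phi')$.
Comparing the coefficients of the second sheets in the two lists shows that these are close
only if $\nu=\nu'=0$.

\smallskip\noindent{\bf The color is constant on $Z$.}
For all but boundedly many $x\in V_l$, \eqref{third} shows that $x$, its neighbor in the
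sheet $kl$, $y$ and $y^*$ all have the same color. Hence, with boundedly many exceptions,
the coloring of $V_k$ is invariant under a translation $\alpha$. In the three cases for
$\Psi$, this $\alpha$ is the signed sum of the voltages of
\[
\{kl,\ov{jl},jk\},\qquad\{kl,jl,jk\},\qquad\{kl,\ov{kl}\}.
\]
The linear forms $\alpha$ and $\beta$ are independent, unless $\Phi'$ is adjacent and
$\Psi=\{il,\ov{ij},jl\}$.

Suppose they are independent, and that the color changes at a break near $z\in V_k$. There
are long monochromatic arcs on both sides of it. So both colors appear within a bounded
distance of $z+\alpha$ on $Z$, and the color changes at a break there too. After boundedly
many repetitions a break recurs. This gives $\nu\alpha=\nu'\beta$ with $\nu\ne0$ and
$\nu,\nu'$ bounded, contrary to (G1).

It remains to treat the case where $\Phi'$ is adjacent and $\Psi=\{il,\ov{ij},jl\}$. The
reversed route has the same circle $Z$ and the same breaks, with $k$ and $l$ interchanged. So
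we may assume that it is in this exceptional case as well. Now $\Psi$ and $\Phi'$ share only
the sheet $jl$. Comparing coefficients as above, an edge can be defective for both only if it
is the missing edge of $jl$. Thus \eqref{third} applies to every other break $xy$ in the sheet
$jl$. The vertices $y$ and $y^*$ lie just beyond this break, as seen from $x$, and if $y=z_0$
then the alternative which holds is $y^*$. So the color does not change there. The reversed
route deals with the breaks in the sheet $jk$ in the same way. The only break left is the
missing edge of the face $\{jk,jl,kl\}$. A coloring of a circle cannot change at exactly one
place, so the color is constant on $Z$.

\smallskip
Every port meets $Z$, with one possible exception. In the diagonal case, if the sheet $kl$ has
a cut, then the endpoint $x\in V_l$ of its missing edge is a port off $Z$. The cut of $\Psi$
belongs to a different sheet, so by (G1) the edge of the last sheet of $\Psi$ at $x$ is not
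defective. By \eqref{third}, $x$ has the color of $Z$.
\end{proof}

Now fix a good route which is infinite in the forward direction, and a straight square
$\sigma_{p_0}$ on it. Let $\Lambda$ be the set of lines which contain no forward marker at any
straight square $\sigma_n$ with $n\ge p_0$. It is closed and $F$--invariant. A line of
$\Lambda$ contains backward markers at all these squares. By Proposition~\ref{grow}(3), applied
to the reversed route, \emph{$\Lambda$ contains no axis}.

\begin{theorem}\label{carry}
No proper finitely generated cyclonormal subgroup of $F$ carries a line of $\Lambda$.
\end{theorem}

\begin{proof}
Fix $\ell\in\Lambda$. For a straight square $\sigma_n$, split the longitudinal vertex of
$Y_{\sigma_n}$ into one vertex for each component of $\Wh_n(\ell)$. The result is a connected
graph $Y_n'$. Its fundamental group is a free factor $H_n$ of $F$ which carries $\ell$. Also
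$H_n=F$ if and only if $\Wh_n(\ell)$ is connected.

\smallskip\noindent{\bf Claim.} \emph{If a finitely generated cyclonormal subgroup $P$ carries
$\ell$, then $H_n$ is conjugate into $P$ for all large $n$.}

We may assume $\ell\subset T_P$. Suppose $g\ell$ and $g'\ell$ contain a common backward marker
at $\sigma_n$. By Proposition~\ref{grow}(2), they share a segment of length at least
$2^{(n-p_0)/4}$ in $\wt Y_{p_0}^-$. Since $\Lambda$ is closed and contains no axis,
Lemma~\ref{cyclo} shows that $gP=g'P$ once $n$ is large. So we may label each backward marker
lying on $g\ell$ by the coset $gP$.

The line $\ell$ has backward markers at arbitrarily late squares. So Proposition~\ref{cover}
applies to the reversed route, and $\ell$ covers the rail which defines the backward markers at
$\sigma_n$. In a given lift of its face, all markers at distance at least $m$ from the ends
therefore have the same label. Indeed, any two consecutive ones lie on a common translate of
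$\ell$. Give this label to the corresponding lift of the transverse vertex.

By Proposition~\ref{grow}(1), if $g\ell$ passes through this lift, then it contains one of these
markers, because $K-R>2m+R$. So the lift has label $gP$. It follows that two transverse vertices
have the same label whenever they are adjacent to a longitudinal vertex through ports in the same
component of $\Wh_n(\ell)$. Thus the label is constant on a copy of $\wt Y_n'$ in
$\wt Y_{\sigma_n}$. The labelling is equivariant, so the stabilizer of that copy lies in a
conjugate of $P$. This proves the claim.

\smallskip
Let $A$ be a free factor of least rank carrying $\ell$. By the claim and minimality, $H_n$ is
conjugate to $A$ for all large $n$. The graph $Y_n'$ has a circuit of length two. So $A$ contains
an element $h_n\ne1$ whose lengths in $Y_n^+$ and $Y_n^-$ are bounded in terms of $N$.

Choose straight squares with indices $n_1<p<n<q<n_2$, all large and far apart. By
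Proposition~\ref{grow}(3), the axis of $h_{n_1}$ has no backward marker at $\sigma_p$, so it has
a forward marker there. Similarly the axis of $h_{n_2}$ has a backward marker at $\sigma_q$. By
Proposition~\ref{wh}, the union of their Whitehead graphs at $\sigma_n$ is connected. Both axes
are carried by $H_n$, so each edge of this union has its endpoints in one component of
$\Wh_n(\ell)$. Hence $\Wh_n(\ell)$ is connected and $A=F$.

Thus $H_n=F$ for all large $n$, and the claim gives $P=F$.
\end{proof}

\section{Constructing Fully Irreducibles}

We first identify the limit trees, and then prove part (1) of Theorem~\ref{main}.

\begin{limittheorem}
Consider a sequence of finite good routes through a fixed square, whose two halves have lengths
tending to infinity. Suppose the marked graphs at their two ends converge projectively to trees
$T^-$ and $T^+$. Then $T^-$ and $T^+$ are free and arational, and their dual laminations are
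disjoint.
\end{limittheorem}

\begin{proof}
After passing to a subsequence, the routes converge to a bi-infinite good route. Fix a straight
square $\sigma_{p_0}$ on it, and define $\Lambda$ as above. Write $T=T^+=\lim X_\nu/\lambda_\nu$,
where $X_\nu$ is the graph at the forward end of the $\nu$th route.

Every axis contains a forward marker somewhere. So $|g|_{X_\nu}\to\infty$ for each $g\ne1$, by
Proposition~\ref{grow}(3), and $\lambda_\nu\to\infty$. The graphs $X_\nu$ have bounded size, so
$T\in\partial CV_r$.

\smallskip\noindent{\bf Claim.} $L(T)\subset\Lambda$.

Suppose not. Then there are a forward marker $w$ and elements $g_\mu$, with $|g_\mu|_T\to0$, whose
axes all contain $w$. Let $\sigma_n$ be a sufficiently late straight square. There are at most $6N$
orbits of oriented forward markers at $\sigma_n$. Apply Proposition~\ref{grow}(2) to a descendant
of $w$ at a straight square a bounded number of steps before $\sigma_n$. We find two descendants of
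$w$ of the form $w_1$ and $h_nw_1$, with $h_n\ne1$, which occur in this order and with the same
orientation. Their distance, and hence $|h_n|_{Y_n^+}$, is bounded in terms of $N$.

Replace $g_\mu$ by its inverse if necessary. There is an integer $e$, independent of $\mu$, such
that $w_1$, $h_nw_1$ and $g_\mu^ew_1$ are edge-disjoint and occur in this order on the axis of
$g_\mu$. For large $\nu$, let $x$ be the initial vertex of the first descendant of $w_1$ in
$\wt X_\nu$. Then $x$, $h_nx$ and $g_\mu^ex$ occur in this order on the axis. Therefore
\[
|h_n|_{X_\nu}\le e\,|g_\mu|_{X_\nu}.
\]
Letting first $\nu$ and then $\mu$ tend to infinity, we see that $h_n$ is elliptic in $T$.

It follows that infinitely many $h_n$ are conjugate into a single branch point stabilizer $P$.
Translate their axes so that they lie in $T_P$ and meet a fixed finite subtree, and take a limit
line. By Proposition~\ref{grow}(3), the axis of $h_n$ has no forward marker at any straight square
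far enough before $\sigma_n$. So the limit line belongs to $\Lambda$ and is carried by $P$. This
contradicts Theorem~\ref{carry} and proves the claim.

\smallskip
Since $\Lambda$ contains no axis, $T$ is free. Suppose a proper free factor contained nontrivial
elements of arbitrarily small translation length in $T$. It would then carry a line of $L(T)$,
contrary to the claim and Theorem~\ref{carry}. So $T$ is arational.

The same arguments apply to $T^-$. At $\sigma_{p_0}$, a line of $L(T^+)$ has no forward marker, and
a line of $L(T^-)$ has no backward marker. By Proposition~\ref{grow}(1), no line belongs to both.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
Choose a corner $u$ of each square $\sigma$ equivariantly, and put $x(\sigma)=\pi(Y_u)$. Since
$\Sigma$ is compact, nearby squares give points at uniformly bounded distance in $FF_r$.

We claim that there is a constant $C$ with the following property. For every $D$ there is an
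integer $S$ such that every good route $\sigma_{-S},\dots,\sigma_S$ satisfies
\[
\big(x(\sigma_{-S}),x(\sigma_S)\big)_{x(\sigma_0)}\le C
\qquad\text{and}\qquad
d\big(x(\sigma_0),x(\sigma_{\pm S})\big)\ge D,
\]
where the first expression is the Gromov product. Otherwise there is a sequence of good routes, with
$S\to\infty$, along which the Gromov product tends to infinity or one of the two distances stays
bounded. Translate so that $\sigma_0$ lies in a finite set, and pass to a subsequence so that
$\sigma_0$ is fixed and the graphs at both ends converge. By Theorems~\ref{limit} and~\ref{BR}, the
points $x(\sigma_{-S})$ and $x(\sigma_S)$ converge to distinct points of $\partial FF_r$. This rules
out both possibilities.

Take $D$ large compared with $C$ and the hyperbolicity constant of $FF_r$. By the local-to-global
principle for hyperbolic spaces, the points $x(\sigma_{nS})$ along any good route form a uniform
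quasigeodesic. By Lemma~\ref{routes}, a square $\sigma$ is joined to each translate $\gamma\sigma$ by
a good route, and the length of this route is bounded below linearly in the word length of $\gamma$.
Hence the orbit map of $\pi_1\Sigma$ to $FF_r$ is a quasi-isometric embedding. In particular
$\ker\rho$ is finite, and therefore trivial. We put $\Gamma=\rho(\pi_1\Sigma)$.
\end{proof}

Every nontrivial element of $\Gamma$ generates an undistorted cyclic subgroup. So it acts
loxodromically on $FF_r$ and is fully irreducible.

\section{Constructing Atoroidal Fully Irreducibles}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
It remains to show that the nontrivial elements of $\Gamma$ are atoroidal. Suppose, after passing to a
power, that $\gamma\ne1$ and that $\rho(\gamma)$ fixes the conjugacy class of some $g\ne1$. Join a
square $\sigma$ to $\gamma^\nu\sigma$ by a good route. The lengths of these routes tend to infinity
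with $\nu$, while the length of $g$ in the graphs at their ends stays bounded.

At a straight square near the middle of the route, the axis of $g$ contains a forward or a backward
marker. By Proposition~\ref{grow}(3), the length of $g$ at one of the two ends is exponentially large
in the length of the route. This is a contradiction.
\end{proof}

\begin{exttheorem}
The group $\Gamma$ embeds quasi-isometrically in the co-surface graph. Its preimage in
$\operatorname{Aut}(F_r)$ is a hyperbolic group, which is an extension of $F_r$ by a closed surface
group.
\end{exttheorem}

\begin{proof}
Theorem~\ref{main} verifies the hypotheses of Theorem~\ref{DT}.
\end{proof}

\end{document}
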